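\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\Al}{\mathfrak{A}}
\newcommand{\Ecay}{E_{\mathrm{Cay}}}
\newcommand{\Ecom}{E_{\mathrm{com}}}
\newcommand{\Eeq}{E_{\mathrm{eq}}}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
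\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{claim}{Claim}
\newtheorem{hyp}{Hypothesis}

\begin{document}

\title{On computable geometric invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Rice's theorem for the geometry of finitely presented groups: every non-trivial property that is invariant under quasi-isometry or under commensurability, or that depends only on the Cayley graph, is undecidable. For finite complexes there is just one exception: a computable homotopy invariant that is unchanged, or multiplicative, under finite coverings is a function of the Euler characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

The Cayley graph of a finitely generated group is a point of the Gromov space \(\MM_*\) of pointed proper metric spaces, and Gromov~\cite{Gromov} proposed to study groups through the quasi-isometry invariants of that point. \'Alvarez L\'opez and Candel~\cite{AC} extended Hjorth's theory of turbulence~\cite{Hjorth} to the quasi-isometry relation over \(\MM_*\). They deduced that every Borel assignment of countable structures to quasi-isometry classes is constant, up to isomorphism, on a residual set. They offered this as an analogue for metric spaces of Gromov's principle that nothing non-trivial is true of all finitely presented groups. The principle itself concerns a countable set of objects, for which the natural substitute for a Borel map is an algorithm. We prove the corresponding theorem for groups, and it has no exceptional set: every computable quasi-isometry invariant of finitely presented groups is constant.

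Section~\ref{s:ergodicity} introduces the effective counterpart of generic ergodicity, together with a criterion for it. The model is the theorem of Rice~\cite{Rice} that no non-trivial property of the function computed by a program is decidable. Rauzy~\cite{Rauzy} has shown that the same is true for groups given by recursive presentations. It is false for finite presentations, since the abelianization and the number of subgroups of each finite index can be computed. The classical substitute is the theorem of Adian~\cite{Adian} and Rabin~\cite{Rabin} that Markov properties are undecidable. A property is Markov if some finitely presented group has it and some other embeds in no finitely presented group that has it. This covers finiteness, amenability and hyperbolicity, for instance.

Properties outside the scope of that theorem have been treated individually. Bridson and Wilton~\cite{BW} proved that the existence of a non-trivial finite quotient is undecidable, and they obtained undecidability results for largeness and for the virtual first Betti number. Bounded cohomology is treated in~\cite{FLM}. The complexity of the relations themselves is studied in~\cite{ALM} for finitely presented groups, and in~\cite{Thomas} for finitely generated groups. Our criterion uses no information about a property other than its invariance.

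Section~\ref{s:switch} constructs a sequence of finitely presented groups that records the behaviour of a machine. One output makes the group trivial, and another makes a prescribed finite subgroup survive in a finite quotient. This is a refinement of the first of the above results of Bridson and Wilton, with a different and short proof.

In Sections~\ref{s:Cayley} and~\ref{s:commensurability} these groups are applied to four equivalence relations over the set \(\PP\) of finite presentations. Let \(G(P)\) be the group defined by \(P\in\PP\), and let \(\Cay(P)\) be its Cayley graph for the given generators, without labels, loops or multiple edges. Two presentations are related by \(\Ecay\) if their Cayley graphs are isomorphic, and by \(E_{QI}\) if these graphs are quasi-isometric. They are related by \(\Ecom\) if their groups have isomorphic subgroups of finite index, and by \(\Eeq\) if moreover the two indices can be taken equal. Thus \(\Ecay\subseteq E_{QI}\) and \(\Eeq\subseteq\Ecom\subseteq E_{QI}\). The main point is that any finitely presented group is the group of coinvariants of a finite group action on a group \(N\), where another action of the same finite group on \(N\) has trivial coinvariants. The two semidirect products have the same geometry.

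Sections~\ref{s:complexes} and~\ref{s:Euler} pass from groups to finite complexes. Invariants that are multiplicative under finite coverings were called characteristic numbers by Milnor and Thurston~\cite{MT}, in the case of manifolds. For complexes, the Euler characteristic \(\chi\) is a computable example. Levitt~\cite{Levitt} characterized \(\chi\) among homotopy invariants by the existence of a local formula. We characterize it by computability, using homological stability and the Barratt--Priddy--Quillen--Segal theorem.

The results are the following two theorems. The terms from computability theory are defined in Section~\ref{s:ergodicity}.

\begin{theorem}\label{t:groups}
If \(E\) is \(\Ecay\), \(E_{QI}\), \(\Eeq\) or \(\Ecom\), then the only decidable \(E\)-saturated subsets of \(\PP\) are \(\emptyset\) and \(\PP\). More precisely:
\begin{enumerate}[\upshape(i)]
\item If \(E\) is \(\Ecay\) or \(E_{QI}\), an oracle computes a non-constant \(E\)-invariant map \(\PP\to\N\) if and only if it computes the halting problem.
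\item If \(E\) is \(\Eeq\) or \(\Ecom\), an oracle computes a non-constant \(E\)-invariant map \(\PP\to\N\) if and only if it has PA degree.
\item All four relations are computably \(F\)-ergodic for every co-c.e.\ equivalence relation \(F\). The relations \(\Ecay\) and \(E_{QI}\) are also computably \(F\)-ergodic for every c.e.\ equivalence relation \(F\).
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:complexes}
Let \(\theta\) be a computable real-valued homotopy invariant of connected finite simplicial complexes, and let \(\alpha\in\R\). Suppose that \(\theta(\widehat X)=d^\alpha\theta(X)\) for every connected \(d\)-fold covering \(\widehat X\to X\). Then \(\theta(X)\) depends only on \(\chi(X)\). In particular:
\begin{enumerate}[\upshape(i)]
\item A decidable property that is invariant under homotopy equivalences and finite coverings depends only on the sign of \(\chi\).
\item A computable homotopy invariant that is multiplicative under finite coverings is a linear combination of \(\chi\) and \(|\chi|\).
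\end{enumerate}
\end{theorem}

Theorem~\ref{t:groups} gives an exact algorithmic form of Gromov's principle. A geometric property can be decided for all finitely presented groups only if it holds for all of them or for none.

\section{Computable ergodicity}\label{s:ergodicity}

Let \(\varphi_0,\varphi_1,\dots\) be the standard enumeration of the partial computable functions, and let
\[
D_i=\{\,e\in\N\mid\varphi_e(e)=i\,\}\qquad(i=0,1).
\]
A set is \emph{c.e.} if an algorithm enumerates it, and \emph{co-c.e.} if its complement is c.e. The set \(D_0\) is equivalent to the halting problem, and it is not co-c.e.

An oracle has \emph{PA degree} if it computes a function \(h:\N\to\{0,1\}\) that equals \(1\) on \(D_0\) and \(0\) on \(D_1\). No such \(h\) is computable, because \(h=\varphi_e\) is contradictory at \(e\). An oracle of PA degree computes a member of every non-empty effectively closed subset of \(\{0,1\}^\N\), and some oracles of PA degree do not compute the halting problem~\cite{JS,Soare}. A real-valued function is \emph{computable} if an algorithm approximates its values to any requested precision.

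In this section \(X\) is a decidable set of finite objects, such as \(\PP\), and \(E\) is an equivalence relation over \(X\). A map on \(X\) is \emph{\(E\)-invariant} if it is constant on each class.

\begin{defn}[{Cf.\ \cite[Section~3]{AC}}]
Let \(F\) be an equivalence relation over \(\N\). The relation \(E\) is \emph{computably \(F\)-ergodic} if every computable map \(X\to\N\) that sends \(E\)-related points to \(F\)-related points has its image in a single \(F\)-class.
\end{defn}

\begin{defn}\label{d:linked}
Points \(a,b\in X\) are \emph{linked} for \(E\) if there are computable sequences \((a_e)\) and \((b_e)\) in \(X\) such that:
\begin{enumerate}[(i)]
\item if \(e\in D_0\), then \(a_e\,E\,a\) and \(b_e\,E\,b\); and
\item if \(e\in D_1\), then \(a_e\,E\,b_e\).
\end{enumerate}
They are \emph{strongly linked} if the sequences can be chosen so that, in addition, \(a_e\,E\,b_e\) for all \(e\notin D_0\).
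\end{defn}

\begin{lemma}\label{l:linked}
Let \(a\) and \(b\) be linked for \(E\), and let \(E'\supseteq E\) be an equivalence relation with \((a,b)\notin E'\).
\begin{enumerate}[\upshape(i)]
\item Every oracle that enumerates the complement of \(E'\) has PA degree. In particular, \(E'\) is not co-c.e.
\item If \(a\) and \(b\) are strongly linked, then \(E'\) computes the halting problem and is not c.e.
\end{enumerate}
\end{lemma}

\begin{proof}
For every \(e\), one of the pairs \((a,a_e)\), \((a_e,b_e)\), \((b_e,b)\) lies outside \(E'\). Enumerate the complement of \(E'\) until one of them appears. Put \(h(e)=1\) if that pair is \((a_e,b_e)\), and \(h(e)=0\) otherwise. By Definition~\ref{d:linked}, \(h=1\) on \(D_0\) and \(h=0\) on \(D_1\). This proves~(i).

In case~(ii), \((a_e,b_e)\in E'\) if and only if \(e\notin D_0\), and both assertions follow.
\end{proof}

\begin{cor}\label{c:linked}
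Suppose that some point of \(X\) is linked to every point. Then every non-constant \(E\)-invariant map \(X\to\N\) has PA degree, and \(E\) is computably \(F\)-ergodic for every co-c.e.\ \(F\).

If some point is strongly linked to every point, then every such map computes the halting problem, and \(E\) is also computably \(F\)-ergodic for every c.e.\ \(F\).
\end{cor}

\begin{proof}
Apply Lemma~\ref{l:linked} with \(E'\) the pull-back of equality, or of \(F\), by the map in question.
\end{proof}

\begin{rem}
The usual proof of Rice's theorem uses one sequence that switches between two given classes. That is impossible for \(E_{QI}\). It is decidable whether a group has a subgroup of index at most two with infinite abelianization, and this test separates the groups quasi-isometric to \(\Z\) from the finite groups. This is the reason for using two sequences.
\end{rem}

\section{A class of superperfect groups}\label{s:switch}

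A group \(K\) is \emph{superperfect} if \(H_1(K;\Z)=H_2(K;\Z)=0\). This section proves the following result.

\begin{prop}[{Cf.\ \cite[Theorems~A and~C]{BW}}]\label{p:switch}
For every finite group \(\Lambda\), there is a computable sequence of finite presentations of superperfect groups \(K_e\), and of words defining homomorphisms \(\iota_e:\Lambda\to K_e\), such that:
\begin{enumerate}[\upshape(i)]
\item if \(e\in D_0\), then \(K_e\) is trivial;
\item if \(e\notin D_0\), then \(\iota_e\) is injective; and
\item if \(e\in D_1\), then \(\Lambda\) injects into a finite quotient of \(K_e\).
\end{enumerate}
\end{prop}

We start with a ring. The encoding of a machine by relations that have finite models goes back to Gurevich~\cite{Gurevich} for semigroups and to Slobodskoi~\cite{Slobodskoi} for groups.

\begin{lemma}\label{l:ring}
There are a finitely presented unital \(\FF_2\)-algebra \(R\) and a computable sequence of monomials \(w_e\) in its generators such that \(w_e=0\) if and only if \(e\in D_0\), and \(w_e\) is non-zero in some finite quotient of \(R\) if \(e\in D_1\).
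\end{lemma}

\begin{proof}
By~\cite{Minsky}, there is a machine with finitely many states and with counters \(n_1,\dots,n_l\in\N\) that behaves as follows. Started in a state \(q_*\) with counters \((e,0,\dots,0)\), it stops in the state \(q_0\) if \(e\in D_0\), stops in the state \(q_1\) if \(e\in D_1\), and otherwise never stops. Each state \(q\ne q_0,q_1\) carries one instruction, of one of two types:
\begin{enumerate}[(a)]
\item increase \(n_i\) by one and go to \(q'\);
\item if \(n_i>0\), decrease it by one and go to \(q'\); otherwise go to \(q''\).
\end{enumerate}
Add a clock \(n_0\), which starts at \(0\) and increases by one at every step. A configuration is a pair \((q,n)\) with \(n\in\N^{l+1}\).

The algebra \(R\) is generated by the states and by symbols \(x_0,\dots,x_l,a_1,\dots,a_l\). Its relations say that any two of these symbols with different subscripts commute, that \(q_0=0\), and that
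\[
q=q'x_0x_i\quad\text{in case (a)},\qquad
qx_i=q'x_0,\ \ qa_i=q''x_0a_i\quad\text{in case (b)}.
\]
Associate with \((q,n)\) the monomial \(q\,x_0^{n_0}\,x_1^{n_1}a_1\cdots x_l^{n_l}a_l\). By the relations, a step of the machine does not change this element of \(R\). Let \(w_e\) be the monomial of the initial configuration with input \(e\). Then \(w_e=0\) for \(e\in D_0\).

Let \(e\notin D_0\). Join each configuration to its successor, and let \(\CC\) be the connected component of the initial configuration. The forward runs of any two members of \(\CC\) meet, so \(\CC\) has no configuration with state \(q_0\). If \(e\in D_1\), then \(\CC\) is finite. Indeed, all its members lead to the final configuration, each configuration has finitely many predecessors, and the clock bounds the length of backward runs.

If \(e\in D_1\), let \(I=\{0,\dots,L\}^{l+1}\), with \(L\) so large that \(n\in I\) for all \((q,n)\in\CC\). Otherwise let \(I=\N^{l+1}\). Let \(V\) be the vector space over \(\FF_2\) with basis consisting of \(z\) and of vectors \(u_n\), \(n\in I\). Put \(u_n=0\) for \(n\notin I\), and let \(\epsilon_0,\dots,\epsilon_l\) be the unit vectors of \(\N^{l+1}\). Let every generator of \(R\) annihilate \(z\), and define
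\[
x_iu_n=u_{n+\epsilon_i},\qquad
a_iu_n=\begin{cases}u_n&\text{if }n_i=0,\\0&\text{otherwise,}\end{cases}\qquad
qu_n=\begin{cases}z&\text{if }(q,n)\in\CC,\\0&\text{otherwise.}\end{cases}
\]
The commutation relations and \(q_0=0\) hold. The other relations say that a configuration lies in \(\CC\) exactly when its successor does. So \(V\) is an \(R\)-module, finite if \(e\in D_1\), and \(w_eu_0=z\neq0\).
\end{proof}

For a unital ring \(R\) and \(d\ge5\), the Steinberg group \(\St_d(R)\) has generators \(x_{ij}(r)\), where \(r\in R\) and \(1\le i\ne j\le d\), and relations
\begin{gather*}
x_{ij}(r)x_{ij}(s)=x_{ij}(r+s),\qquad[x_{ij}(r),x_{jk}(s)]=x_{ik}(rs)\quad(i\neq k),\\
[x_{ij}(r),x_{kl}(s)]=1\quad(j\ne k,\ i\ne l).
\end{gather*}
It maps to \(\GL_d(R)\) by elementary matrices. We use three known facts. The group \(\St_d(R)\) is superperfect~\cite[\S5]{Milnor}. The map \(\St_d(\FF_2)\to\SL_d(\FF_2)\) is an isomorphism~\cite[\S9]{Milnor}. If the ring \(R\) is finitely presented, then so is the group \(\St_d(R)\)~\cite{KM}.

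\begin{proof}[Proof of Proposition~\ref{p:switch}]
Take \(R\) from Lemma~\ref{l:ring} and \(d\ge\max\{5,|\Lambda|\}\). Embed \(\Lambda\) in \(\SL_d(\FF_2)\) by permutation matrices. This gives a homomorphism from \(\Lambda\) to \(H=\St_d(R)\). Fix a finite presentation of \(H\). The commutator relations allow us to compute from \(e\) a word representing \(c=x_{12}(w_e)\).

Let \(H_1\) and \(H_2\) be copies of \(H\), and let \(c_1\) and \(c_2\) be the copies of \(c\). Define
\[
K_e=\bigl\langle\,H_1,H_2\bigm|[H_1,c_2H_1c_2^{-1}]=1,\ [H_2,c_1H_2c_1^{-1}]=1\,\bigr\rangle,
\]
and let \(\iota_e\) be the composite \(\Lambda\to H_1\to K_e\). The commutation relations need only be imposed on generators, so the presentation is finite. The use of two copies that can destroy each other is modelled on the Adian--Rabin construction.

\begin{claim}
\(K_e\) is superperfect.
\end{claim}

The group \(H_1*H_2\) is superperfect, and \(K_e\) is obtained from it in two steps. Each step replaces a superperfect group \(G\) by the pushout \(G'\) of a diagram \(G\leftarrow H*H\to H\times H\). By the Mayer--Vietoris sequence, the homotopy pushout of the classifying spaces has no homology in degrees \(1\) and \(2\). Its fundamental group is \(G'\), so \(G'\) is superperfect by Hopf's theorem.

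If \(e\in D_0\), then \(c=1\). The images of the perfect groups \(H_1\) and \(H_2\) are then abelian, hence trivial. This proves~(i). Parts~(ii) and~(iii) follow from the next claim.

\begin{claim}
If \(e\notin D_0\), then \(K_e\) has a permutation representation that is faithful on \(\Lambda\). If \(e\in D_1\), it can be taken on a finite set.
\end{claim}

Let \(\bar R\) be a quotient of \(R\) in which \(w_e\ne0\), chosen finite if \(e\in D_1\). Let \(\Gamma=\GL_d(\bar R)\), and let \(\Omega=(\Gamma\times\Gamma)\rtimes\langle t\rangle\), where the involution \(t\) exchanges the factors. Let \(\psi:H\to\Omega\) be the natural map to the first factor. It is injective on \(\Lambda\), the element \(\psi(c)\) has order two, and
\begin{equation}\label{e:commute}
[\psi(H),t\psi(H)t^{-1}]=1.
\end{equation}
The dihedral group \(\Delta=\langle\psi(c),t\rangle\) has an automorphism \(\beta\) that exchanges its two generators.

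Regard \(\Omega\) as a group of permutations of itself, by left multiplication. Choose representatives \(\omega_j\) of the cosets \(\Delta\omega\), and define a permutation \(s\) of \(\Omega\) by \(s(\delta\omega_j)=\beta(\delta)\omega_j\) for \(\delta\in\Delta\). Then \(s\psi(c)s^{-1}=t\) and \(sts^{-1}=\psi(c)\). Represent \(H_1\) by \(\psi\) and \(H_2\) by \(s\psi s^{-1}\), so that \(c_1\) acts as \(\psi(c)\) and \(c_2\) acts as \(t\). The first family of relations of \(K_e\) is~\eqref{e:commute}, and the second is the conjugate of~\eqref{e:commute} by \(s\).
\end{proof}

\section{The Cayley graph relation}\label{s:Cayley}

If a group \(\Lambda\) acts on a group \(N\) by automorphisms, the group of \emph{coinvariants} is the largest quotient of \(N\) on which \(\Lambda\) acts trivially. Let \(\Sy_k\) and \(\Al_k\) be the symmetric and alternating groups, and let \(\Sy_3\subset\Sy_4\) be the stabilizer of \(1\).

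\begin{lemma}\label{l:N}
For every finite presentation \(P=\langle S\mid\RR\rangle\), there are a finitely presented group \(N\) with an action of \(\Sy_4\), and an invariant finite generating set \(\Sigma\subseteq N\), such that:
\begin{enumerate}[\upshape(i)]
\item the coinvariants of \(\Sy_3\) form a group isomorphic to \(G(P)\), in such a way that \(\Sigma\cup\{1\}\) maps onto \(S\cup S^{-1}\cup\{1\}\); and
\item the coinvariants of \(\Sy_4\) are trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(\Sigma\) consist of symbols \(s_{ij}\), for \(s\in S\) and distinct \(i,j\in\{1,2,3,4\}\). For \(r\in\RR\), let \(r_{ij}\) be the word obtained from \(r\) by replacing each \(s\) with \(s_{ij}\). Define \(N\) by the relations
\begin{equation}\label{e:N}
s_{ij}s_{jk}=s_{ik},\qquad r_{ij}=r_{kj}\qquad(s\in S,\ r\in\RR,\ i,j,k\text{ distinct}).
\end{equation}
The group \(\Sy_4\) acts by permuting subscripts.

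In the coinvariants of \(\Sy_3\), for each \(s\), the elements \(s_{ij}\) with \(i,j\ge2\) coincide. They are trivial because \(s_{23}s_{34}=s_{24}\). The elements \(s_{1j}\) coincide, and we denote their common value by \(s\). The relation \(s_{i1}s_{1k}=s_{ik}\) gives \(s_{i1}=s^{-1}\). After these substitutions, the relations \(r_{ij}=r_{kj}\) with \(i=1\) or \(k=1\) become \(r=1\), and all other relations in~\eqref{e:N} become identities. This proves~(i).

In the coinvariants of \(\Sy_4\), all the \(s_{ij}\) coincide with \(s_{23}\), which is trivial.
\end{proof}

\begin{rem}
The model for \(N\) is the kernel of the sum map from \(G(P)^4\) to the abelianization of \(G(P)\). There \(s_{ij}\) has \(s\) in position \(i\) and \(s^{-1}\) in position \(j\). The triangle relations in~\eqref{e:N} are like those of Dicks and Leary~\cite{DL}.
\end{rem}

Fix \(P\), take \(N\) and \(\Sigma\) as in Lemma~\ref{l:N}, and put \(\Lambda=\Sy_4\). Let \(\rho_1\) be the above action of \(\Lambda\) on \(N\). Let \(\rho_0\) be the action obtained from a surjection \(\Sy_4\to\Sy_3\) and the action of \(\Sy_3\). Both actions preserve \(\Sigma\).

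Take \(K_e\) and \(\iota_e\) from Proposition~\ref{p:switch}, and let \(T_e\) be the set of generators of \(K_e\). For \(i=0,1\), let \(P_e^i\) be the presentation with generators \(\Sigma\sqcup T_e\), whose relations are those of \(N\), those of \(K_e\), and
\[
\iota_e(\lambda)\,\sigma\,\iota_e(\lambda)^{-1}=\rho_i(\lambda)(\sigma)\qquad(\lambda\in\Lambda,\ \sigma\in\Sigma).
\]
These are computable sequences. Let \(P_*\) be the empty presentation of the trivial group.

\begin{lemma}\label{l:collapse}
If \(e\in D_0\), then \(G(P_e^0)\cong G(P)\), \(\Cay(P_e^0)\cong\Cay(P)\), and \(G(P_e^1)\) is trivial.
\end{lemma}

\begin{proof}
The generators in \(T_e\) are trivial, so \(G(P_e^i)\) is the group of coinvariants of \(\rho_i\). Apply Lemma~\ref{l:N}.
\end{proof}

Suppose now that \(e\notin D_0\). Write \(K=K_e\), and regard \(\Lambda\) as a subgroup of \(K\). Choose a set \(\TT\ni1\) of representatives of the cosets \(k\Lambda\). Let \(L\) be the free product of copies \(N_\tau\) of \(N\), \(\tau\in\TT\), and write \(n_\tau\) for the copy of \(n\in N\). For \(i=0,1\), the group \(K\) acts on \(L\) by
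\begin{equation}\label{e:action}
k\cdot n_\tau=(\rho_i(\lambda)(n))_{\tau'},\qquad\text{where }k\tau=\tau'\lambda,\ \tau'\in\TT,\ \lambda\in\Lambda.
\end{equation}
Let \(L\rtimes_iK\) be the corresponding semidirect product. The assignments \(n\mapsto n_1\) and \(k\mapsto k\) respect the relations of \(P_e^i\). They define an isomorphism
\begin{equation}\label{e:semidirect}
G(P_e^i)\cong L\rtimes_iK,
\end{equation}
with inverse given by \(n_\tau\mapsto\tau n\tau^{-1}\) and \(k\mapsto k\).

\begin{prop}\label{p:Cayley}
Every \(P\in\PP\) is strongly linked to \(P_*\) for \(\Ecay\).
\end{prop}

\begin{proof}
By Lemma~\ref{l:collapse}, it suffices to show that \(\Cay(P_e^0)\cong\Cay(P_e^1)\) for \(e\notin D_0\). By~\eqref{e:semidirect}, both graphs have vertex set \(L\times K\). Consider a vertex \((\ell,k)\), and write \(k=\tau\lambda\) with \(\tau\in\TT\) and \(\lambda\in\Lambda\). Right multiplication by \(t\in T_e\) and by \(\sigma\in\Sigma\) takes it to
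\[
(\ell,kt)\quad\text{and}\quad\bigl(\ell\,(\rho_i(\lambda)(\sigma))_\tau,\,k\bigr),
\]
respectively. Since \(\rho_i(\lambda)\) permutes \(\Sigma\), the set of these points does not depend on \(i\). So the two graphs have the same edges.
\end{proof}

\begin{rem}
That a finite group preserving a generating set can be untwisted without changing the Cayley graph is a familiar device. For \(E_{QI}\) alone, one could appeal instead to the results of Papasoglu and Whyte~\cite{PW} on splittings over finite groups.
\end{rem}

\section{The commensurability relation}\label{s:commensurability}

We keep the notation of Section~\ref{s:Cayley}.

\begin{prop}\label{p:com}
Every \(P\in\PP\) is linked to \(P_*\) for \(\Eeq\).
\end{prop}

\begin{proof}
By Lemma~\ref{l:collapse}, it suffices to show that \(P_e^0\,\Eeq\,P_e^1\) for \(e\in D_1\). By Proposition~\ref{p:switch}-(iii), \(K\) has a normal subgroup \(K_0\) of finite index with \(K_0\cap\Lambda=1\). It acts freely on \(K/\Lambda\), so \(\TT\) can be chosen with \(K_0\TT=\TT\). For \(k\in K_0\), formula~\eqref{e:action} then reads \(k\cdot n_\tau=n_{k\tau}\), which does not depend on \(i\). Hence the same group \(L\rtimes K_0\) is a subgroup of index \([K:K_0]\) in both groups~\eqref{e:semidirect}.
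\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:groups}]
Points that are linked, or strongly linked, for a relation remain so for any larger relation. Thus Propositions~\ref{p:Cayley} and~\ref{p:com} and Corollary~\ref{c:linked} give~(iii) and the ``only if'' parts of~(i) and~(ii). They also give the first assertion of the theorem.

Finiteness of \(G(P)\) is a c.e.\ property that is invariant under quasi-isometry. This gives the ``if'' part of~(i).

The relation \(\Ecom\) is c.e., because one can enumerate presentations of the subgroups of finite index, and then isomorphisms between them. So the \(\Ecom\)-invariant maps \(\PP\to\{0,1\}\) that take the value \(0\) at \(P_*\) and the value \(1\) at a fixed presentation of \(\Z\) form an effectively closed set. This set contains the indicator function of the infinite groups. Every oracle of PA degree therefore computes one of its members, which completes the proof of~(ii).
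\end{proof}

\begin{cor}
Every computable real-valued function on \(\PP\) that is invariant under \(\Ecay\) or \(\Eeq\) is constant. In particular, a computable invariant of finitely presented groups that satisfies \(\theta(H)=[G:H]\,\theta(G)\) for all subgroups of finite index is zero.
\end{cor}

\begin{proof}
The relation \(\theta(P)=\theta(P')\) is co-c.e., so Lemma~\ref{l:linked}-(i) applies. A multiplicative invariant is \(\Eeq\)-invariant, hence constant, and \(\theta(1)=2\,\theta(\Z/2)\).
\end{proof}

\begin{cor}
Let \(n\ge4\). Every non-trivial property of closed connected triangulated \(n\)-manifolds that depends only on the quasi-isometry type of the universal cover computes the halting problem.
\end{cor}

\begin{proof}
The usual surgery construction computes from \(P\in\PP\) such a manifold with fundamental group \(G(P)\). The universal cover of a closed manifold is quasi-isometric to its fundamental group. Apply Theorem~\ref{t:groups}-(i).
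\end{proof}

\begin{rem}
Theorem~\ref{t:groups} concerns algorithms that accept every finite presentation. It does not extend to arbitrary subclasses: for instance, the number of ends of a hyperbolic group is computable~\cite{DG}.
\end{rem}

\section{Homogeneous invariants of finite complexes}\label{s:complexes}

In the rest of the paper, \(\theta\) and \(\alpha\) satisfy the following hypothesis.

\begin{hyp}\label{h:theta}
The function \(\theta\) is a computable real-valued homotopy invariant of connected finite simplicial complexes, and \(\theta(\widehat X)=d^\alpha\theta(X)\) for every connected \(d\)-fold covering \(\widehat X\to X\).
\end{hyp}

By homotopy invariance, \(\theta\) extends to connected finite CW complexes, which we simply call \emph{complexes}. The sequences of complexes used below are built with explicit attaching maps, so they can be triangulated algorithmically up to homotopy equivalence.

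\begin{lemma}\label{l:criterion}
Let \((X_e)\) and \((Y_e)\) be computable sequences of complexes. Suppose that \(X_e\simeq X\) and \(Y_e\simeq Y\) for \(e\in D_0\). Suppose also that, for \(e\in D_1\), the complexes \(X_e\) and \(Y_e\) have homotopy equivalent connected coverings of the same finite degree. Then \(\theta(X)=\theta(Y)\).
\end{lemma}

\begin{proof}
Equality of the values of \(\theta\) is a co-c.e.\ equivalence relation. By Hypothesis~\ref{h:theta}, \(X\) and \(Y\) are linked for it. Apply Lemma~\ref{l:linked}-(i).
\end{proof}

For \(p\ge2\), let \(M_p\) be the complex of the presentation \(\langle\gamma\mid\gamma^p\rangle\) of \(\Z/p\). Apply Proposition~\ref{p:switch} with \(\Lambda=\Z/p\). Add to the presentation of \(K_e\) the generator \(\gamma\), a relation identifying it with \(\iota_e(\gamma)\), and the relator \(\gamma^p\). The presentation complex then contains \(M_p\).

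Since \(K_e\) is superperfect, the first homology group of this complex vanishes, and its second homology group has a basis of spherical classes by Hopf's theorem. Simplicial maps of spheres representing such a basis can be found by exhaustive search. Attach \(3\)-cells along them, as in Kervaire~\cite{Kervaire}. This gives a computable sequence of acyclic complexes \(C_e\supseteq M_p\) with \(\pi_1C_e=K_e\). If \(e\in D_0\), then \(C_e\) is contractible. If \(e\in D_1\), then \(\gamma\) has order \(p\) in a finite quotient of \(\pi_1C_e\).

\begin{lemma}\label{l:spheres}
For every complex \(X\) and every \(j\ge2\), \(\theta(X\vee S^j\vee S^{j+1})=\theta(X)\).
\end{lemma}

\begin{proof}
Take \(p=6\), and consider the elements \(u_0=\gamma^2-\gamma+1\) and \(u_1=\gamma^2-1\) of the group ring \(\Z[\Z/6]\). Let \(U_i\) be obtained from \(M_6\vee S^j\) by attaching a \((j+1)\)-cell along \(u_i\cdot[S^j]\). Put
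\[
X_e=X\vee(C_e\cup_{M_6}U_0),\qquad Y_e=X\vee(C_e\cup_{M_6}U_1).
\]
The augmentations of \(u_0\) and \(u_1\) are \(1\) and \(0\). So \(U_0/M_6\) is contractible and \(U_1/M_6\simeq S^j\vee S^{j+1}\). For \(e\in D_0\), it follows that \(X_e\simeq X\) and \(Y_e\simeq X\vee S^j\vee S^{j+1}\).

The universal cover \(\widetilde U_i\) is obtained from the simply connected complex \(\widetilde M_6\) by adding six \(j\)-spheres and six \((j+1)\)-cells. The cells are attached to the spheres by the integer matrix of multiplication by \(u_i\) on \(\Z[\Z/6]\). Each \(u_i\) is a monic quadratic divisor of \(\gamma^6-1\), so the cokernel of this matrix is \(\Z^2\). The two matrices thus have the same Smith normal form, and \(\widetilde U_0\simeq\widetilde U_1\) relative to \(\widetilde M_6\).

For \(e\in D_1\), take a finite quotient \(Q\) of \(K_e\) in which \(\gamma\) has order \(6\). Consider the associated coverings of \(X_e\) and \(Y_e\), trivial over \(X\). They are obtained from the same covering of \(X\vee C_e\) by attaching \(\widetilde U_0\) or \(\widetilde U_1\), respectively, along each copy of \(\widetilde M_6\). Hence they are homotopy equivalent, and Lemma~\ref{l:criterion} applies.
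\end{proof}

\begin{lemma}\label{l:torsion}
Let \(Y\) be a complex, and let \(g\in\pi_1Y\) have finite order \(p\ge2\). Suppose that \(g\) has the same order in some finite quotient of \(\pi_1Y\). Then \(\theta(Y\cup_ge^2)=\theta(Y\vee S^2)\).
\end{lemma}

\begin{proof}
Let \(C\) and \(C'\) be copies of \(C_e\). Form \(X_e\) from \(Y\sqcup C\sqcup C'\) by adding a cylinder that joins the loop \(g\) to the loop \(\gamma\) of \(C\), and a segment that joins \(C\) to \(C'\). Form \(Y_e\) from \(Y\sqcup C\sqcup C'\) by adding a segment that joins \(Y\) to \(C\), and a cylinder that joins the loops \(\gamma\) of \(C\) and \(C'\). If \(e\in D_0\), then \(X_e\simeq Y\cup_ge^2\) and \(Y_e\simeq Y\vee S^2\).

Let \(e\in D_1\). Take finite quotients \(Q_1\) of \(\pi_1Y\) and \(Q_2\) of \(K_e\) in which \(g\) and \(\gamma\) have order \(p\). Both groups act freely on the set \(Q_1\times Q_2\), where \(g\) and \(\gamma\) act as conjugate permutations. After conjugating one of the actions, we can assume that these permutations are equal. Let \(Q\) be the permutation group generated by both actions, and let \(d=|Q|\). The maps of \(\pi_1Y\) and \(K_e\) to \(Q\) define connected \(d\)-fold coverings of \(X_e\) and \(Y_e\).

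Each covering consists of the same covering \(Z\) of \(Y\sqcup C\sqcup C'\), together with \(d\) segments and \(d/p\) cylinders. The ends of the cylinders are attached along lifts of \(g^p\) or \(\gamma^p\), which are null-homotopic in \(Z\). Up to homotopy, each cylinder can therefore be replaced by a segment with a \(2\)-sphere wedged on. So both coverings are homotopy equivalent to the wedge of the components of \(Z\), of \(d/p\) copies of \(S^2\), and of \(d+d/p-|\pi_0Z|+1\) circles. Lemma~\ref{l:criterion} applies.
\end{proof}

\begin{cor}\label{c:torsion}
Let \(Y\) and \(g\) be as in Lemma~\ref{l:torsion}. If \(Y\cup_ge^2\simeq Y'\vee S^2\) for a complex \(Y'\), then \(\theta(Y)=\theta(Y')\). In particular, \(\theta(X\vee M_p)=\theta(X)\) for every complex \(X\).
\end{cor}

\begin{proof}
By Lemma~\ref{l:spheres}, and by Lemma~\ref{l:torsion} applied to \(Y\vee S^3\),
\[
\theta(Y)=\theta(Y\vee S^3\vee S^2)=\theta(Y'\vee S^2\vee S^3)=\theta(Y').
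\]
For the last assertion, observe that \(M_p\cup_\gamma e^2\simeq S^2\).
\end{proof}

Suppose that the normal closure \(\Pi\) of \(g\in\pi_1Y\) is perfect. Quillen's plus construction with respect to \(\Pi\) is then a complex \(Y^+=Y\cup_ge^2\cup e^3\). It has \(\pi_1Y^+=\pi_1Y/\Pi\), and the pair \((Y^+,Y)\) has zero homology and cohomology with all local coefficients on \(Y^+\). Every map on \(Y\) that kills \(\Pi\) extends over \(Y^+\); see~\cite{HH}.

\begin{cor}\label{c:plus}
If \(Y\) and \(g\) are as in Lemma~\ref{l:torsion} and the normal closure of \(g\) is perfect, then \(\theta(Y^+)=\theta(Y)\).
\end{cor}

\begin{proof}
Pinching a sphere off the \(2\)-cell gives a map
\[
Y\cup_ge^2\longrightarrow(Y\cup_ge^2)\vee S^2\subseteq Y^+\vee S^2.
\]
It is the identity on \(Y\) and an isomorphism on \(\pi_1\). Relative to \(Y\), and with coefficients in \(\Z[\pi_1Y^+]\), the homology of both sides is free of rank one and concentrated in degree \(2\). The map sends a generator to a generator. So it is a homotopy equivalence, and Corollary~\ref{c:torsion} applies.
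\end{proof}

\section{The Euler characteristic}\label{s:Euler}

A space is of \emph{finite type} if it is homotopy equivalent to a CW complex with finite skeleta. We use two standard facts (cf.~\cite{Wall}). The total space of a fibration is of finite type if the base and the fibers are. A connected H-space with finitely generated homotopy groups is of finite type.

Fix \(m\ge3\). A \emph{model} of a connected space \(Z\) of finite type is a complex \(X\) of dimension at most \(m\) with an \(m\)-connected map \(X\to Z\). An \(m\)-skeleton is an example. By a theorem of Whitehead~\cite{Whitehead}, any two models of \(Z\) become homotopy equivalent after wedging each with finitely many \(m\)-spheres.

\begin{defn}
For \(n\in\Z\), let \(\theta(Z;n)\) be the value of \(\theta\) at a wedge of a model of \(Z\) with copies of \(S^m\) and \(S^{m+1}\), chosen so that its Euler characteristic is \(n\).
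\end{defn}

This is independent of the choices, by Whitehead's theorem and Lemma~\ref{l:spheres}. If \(X\) is a complex of dimension at most \(m\), then \(\theta(X;\chi(X))=\theta(X)\). A finite covering of a model is a model of the corresponding covering. Therefore, for every connected \(d\)-fold covering \(\widehat Z\to Z\),
\begin{equation}\label{e:cover}
\theta(\widehat Z;dn)=d^\alpha\,\theta(Z;n).
\end{equation}

\begin{lemma}\label{l:acyclic}
Let \(\Phi\to Z\to Z'\) be a homotopy fiber sequence of connected spaces, with \(Z\) and \(Z'\) of finite type. Suppose that \(H_i(\Phi;\Z)=0\) for \(1\le i\le m\). Suppose also that \(\pi_1\Phi\) is the normal closure of an element of order \(3\) that survives in a finite quotient of \(\pi_1Z\). Then \(\theta(Z;n)=\theta(Z';n)\) for all \(n\).
\end{lemma}

\begin{proof}
The kernel of the surjection \(\pi_1Z\to\pi_1Z'\) is the image of \(\pi_1\Phi\). So it is perfect, and it is the normal closure of the image \(g\) of the given element.

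Let \(X\) be a model of \(Z\). The map \(X\to Z'\) extends to a map \(X^+\to Z'\), which is an isomorphism on \(\pi_1\). Take homology with coefficients in \(\Z[\pi_1Z']\). By the Serre spectral sequence, \(Z\to Z'\) induces isomorphisms in degrees at most \(m\). Hence \(X^+\to Z'\) induces isomorphisms in degrees less than \(m\) and a surjection in degree \(m\). By the Hurewicz theorem, \(X^+\) is a model of \(Z'\).

Since \(\chi(X^+)=\chi(X)\), the result follows from Corollary~\ref{c:plus}, applied to the wedge of \(X\) with suitable spheres.
\end{proof}

Let \(W\) be a connected pointed CW complex of finite type. For \(k\ge1\), let
\[
B_k=(W^k\times E\Sy_k)/\Sy_k.
\]
This space is of finite type, and \(\pi_1B_k=(\pi_1W)^k\rtimes\Sy_k\). The subgroup \(\Sy_{k-1}\) defines a \(k\)-fold covering of \(B_k\), homotopy equivalent to \(W\times B_{k-1}\). The restriction of this covering map to the base point of \(W\) is the stabilization map \(B_{k-1}\to B_k\).

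Let \(\QQ\) be the base point component of the infinite loop space \(\Omega^\infty\Sigma^\infty(W_+)\). It is an H-space. Its homotopy groups are stable homotopy groups of \(W_+\), so they are finitely generated. The following theorem is known.

\begin{theorem}[\cite{BP,Segal,RW,Krannich}]\label{t:stability}
There are maps \(f_k:B_k\to\QQ\), compatible up to homotopy with stabilization, that induce isomorphisms in homology with all local coefficients on \(\QQ\), in degrees at most \((k-2)/3\).
\end{theorem}

The statement combines two results. The Barratt--Priddy--Quillen--Segal theorem, in the form with local coefficients proved by Randal-Williams~\cite{RW}, gives a map from the mapping telescope of the \(B_k\) to \(\QQ\) that induces isomorphisms in all degrees. By~\cite[Theorem~D-(i)]{Krannich}, the stabilization \(B_k\to B_{k+1}\) induces isomorphisms with abelian local coefficients in degrees at most \((k-2)/3\). That theorem is applied to configurations in a disc with labels in \(W\), letting the dimension of the disc tend to infinity. All local systems on \(\QQ\) are abelian.

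Let \(\Phi_k\) be the homotopy fiber of \(f_k\).

\begin{lemma}\label{l:fiber}
If \(k\ge3m+5\), then \(\Phi_k\) is connected and \(H_i(\Phi_k;\Z)=0\) for \(1\le i\le m\). Moreover, \(\pi_1\Phi_k\) is the normal closure of an element of order \(3\) whose image in \(\Sy_k\) is a \(3\)-cycle.
\end{lemma}

\begin{proof}
Since \(f_k\) is an isomorphism on \(H_1\), the map \(\pi_1B_k\to\pi_1\QQ\) is the abelianization. In particular, \(\Phi_k\) is connected. Pull \(f_k\) back to the universal cover of \(\QQ\). By Theorem~\ref{t:stability}, the resulting map is a homology isomorphism in degrees at most \(m+1\). Its target is simply connected and its homotopy fiber is \(\Phi_k\), so the Serre spectral sequence gives the assertion on homology.

Let \(\pi=\pi_1W\). The commutator subgroup of \(\pi_1B_k\) is \(\Pi=J\rtimes\Al_k\), where \(J\) is the kernel of the sum map \(\pi^k\to\pi^{\mathrm{ab}}\).

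\begin{claim}\label{cl:cycle}
\(\Pi\) is the normal closure in \(\Pi\) of any \(3\)-cycle.
\end{claim}

Write \(a_i\) for the copy of \(a\in\pi\) in position \(i\). The elements \(a_ia_j^{-1}\) generate \(J\), since the subgroup that they generate contains \([a,b]_i=[a_ia_j^{-1},b_ib_l^{-1}]\), for distinct \(i,j,l\). Killing a \(3\)-cycle kills \(\Al_k\), and therefore identifies all the elements \(a_ia_j^{-1}\) with the same \(a\) and \(i\ne j\). These become trivial because \((a_1a_2^{-1})(a_2a_3^{-1})=a_1a_3^{-1}\). This proves the claim.

By the homotopy exact sequence, the perfect group \(\pi_1\Phi_k\) is a central extension of \(\Pi\). Consider the preimage of \(\Al_5\subseteq\Pi\). Its commutator subgroup is a perfect central extension of \(\Al_5\), so it is \(\Al_5\) or \(\SL_2(\FF_5)\). It thus contains an element \(g\) of order \(3\) that maps to a \(3\)-cycle. By Claim~\ref{cl:cycle}, the quotient of \(\pi_1\Phi_k\) by the normal closure of \(g\) is abelian. It is also perfect, hence trivial.
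\end{proof}

From now on let \(k=3m+6\); note that \(k\) does not depend on \(W\). Let \(\T^b\) denote the \(b\)-dimensional torus.

\begin{prop}\label{p:absorb}
Let \(Z\) and \(W\) be connected spaces of finite type, and let \(b\) be the first Betti number of \(W\). Then, for all \(n\in\Z\),
\[
\theta(Z\times W\times\T^b;kn)=k^\alpha\,\theta(Z\times\T^b;n).
\]
\end{prop}

\begin{proof}
The abelian group \(\pi_1\QQ\cong H_1(W;\Z)\times\Z/2\) has rank \(b\). Let \(\QQ'\) be the covering of \(\QQ\) defined by its torsion subgroup. Using the H-space structure, multiply \(b\) loops that represent a basis modulo torsion with the map \(\QQ'\to\QQ\). This gives a homotopy equivalence \(\T^b\times\QQ'\simeq\QQ\).

Let \(A\) be the homotopy fiber of the component \(B_k\to\QQ'\) of \(f_k\). The other component gives a homotopy fiber sequence
\begin{equation}\label{e:A}
\Phi_k\longrightarrow A\longrightarrow\T^b.
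\end{equation}
In particular, \(A\) is connected. The homotopy fiber of \(A\to B_k\) is the loop space of \(\QQ'\). It has finitely many components, each of finite type. So \(A\) is of finite type.

Pull back the covering \(W\times B_{k-1}\to B_k\) to a \(k\)-fold covering \(\widehat A\to A\). The projection to \(W\) and the map in~\eqref{e:A} define a map \(\widehat A\to W\times\T^b\). It is a homotopy pull-back of the map \(W\times B_{k-1}\to W\times\QQ\) whose components are the first projection and the composite of the covering with \(f_k\). Over the base point of \(W\), the latter map is homotopic to \(f_{k-1}\). We thus get a homotopy fiber sequence
\begin{equation}\label{e:Ahat}
\Phi_{k-1}\longrightarrow\widehat A\longrightarrow W\times\T^b.
\end{equation}
In particular, \(\widehat A\) is connected.

The elements of order \(3\) given by Lemma~\ref{l:fiber} survive under the homomorphisms from \(\pi_1A\) and \(\pi_1\widehat A\) to \(\Sy_k\). So Lemma~\ref{l:acyclic} applies to~\eqref{e:A} and~\eqref{e:Ahat}, after multiplying the total spaces and the bases by \(Z\). Together with~\eqref{e:cover}, it gives
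\[
\theta(Z\times W\times\T^b;kn)=\theta(Z\times\widehat A;kn)
=k^\alpha\theta(Z\times A;n)=k^\alpha\theta(Z\times\T^b;n).\qedhere
\]
\end{proof}

\begin{cor}\label{c:absorb}
For every connected space \(W\) of finite type and every \(n\in\Z\),
\[
\theta(W;kn)=k^\alpha\,\theta(\mathrm{pt};n).
\]
\end{cor}

\begin{proof}
Let \(b\) be the first Betti number of \(W\). Let \(W'\) be the classifying space of \(\Z^b\rtimes\Z/2\), where \(\Z/2\) acts by \(-1\). It is of finite type, its first Betti number is zero, and it has a double covering homotopy equivalent to \(\T^b\). By~\eqref{e:cover} and Proposition~\ref{p:absorb} for \(W'\), every connected \(Z\) of finite type satisfies
\begin{equation}\label{e:torus}
\theta(Z\times\T^b;2kn)=2^\alpha\theta(Z\times W';kn)=(2k)^\alpha\theta(Z;n)
\end{equation}
for all \(n\). Apply~\eqref{e:torus} with \(Z=W\), then Proposition~\ref{p:absorb} with \(Z\) a point, and finally~\eqref{e:torus} with \(Z\) a point:
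\begin{align*}
(2k)^\alpha\theta(W;kn)&=\theta(W\times\T^b;2k^2n)\\
&=k^\alpha\theta(\T^b;2kn)=k^\alpha(2k)^\alpha\theta(\mathrm{pt};n).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:complexes}]
Let \(X\) be a complex of dimension at most \(m\), and let \(n=\chi(X)\). The complex \(X\vee M_k\) also has Euler characteristic \(n\), and it has a connected \(k\)-fold covering \(W\). By Corollaries~\ref{c:torsion} and~\ref{c:absorb},
\[
\theta(X)=\theta(X\vee M_k)=k^{-\alpha}\theta(W;kn)=\theta(\mathrm{pt};n).
\]
Any two complexes can be treated with the same \(m\), so \(\theta(X)\) depends only on \(\chi(X)\).

If \(\chi(X)=d\ge2\), compare \(X\) with the universal cover of \(M_d\). If \(\chi(X)=-d<0\), compare it with a connected \(d\)-fold covering of \(S^1\vee S^1\). The remaining cases are those of a point and a circle. This gives
\[
\theta(X)=\begin{cases}
\chi(X)^\alpha\,\theta(\mathrm{pt})&\text{if }\chi(X)>0,\\
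\theta(S^1)&\text{if }\chi(X)=0,\\
|\chi(X)|^\alpha\,\theta(S^1\vee S^1)&\text{if }\chi(X)<0.
\end{cases}
\]
Part~(i) is the case \(\alpha=0\), applied to the indicator function of the property. Part~(ii) is the case \(\alpha=1\), where \(\theta(S^1)=0\) because the circle is a double covering of itself.
\end{proof}

\begin{rem}
Theorem~\ref{t:complexes} does not hold if complexes are replaced by closed oriented smooth manifolds. There the signature is computable and multiplicative, and the vanishing of a rational Pontryagin class is invariant under finite coverings. We do not determine the computable invariants in that setting.
\end{rem}

\end{document}
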